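\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Sat}{\textsc{Sat}}
\newcommand{\NP}{\textsc{NP}}
\newcommand{\PP}{\textsc{P}}
\newcommand{\NAE}{\mathrm{NAE}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\cN}{\mathcal{N}}

\title{Schaefer's dichotomy fails for cubic formulas:\\ The complexity of generalized \Sat{} with $k$ occurrences per variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
By Schaefer's theorem, satisfiability over a finite set $\Gamma$ of Boolean relations is in \PP{} or \NP-complete. If $\Gamma$ contains both constants, this remains true when every variable occurs at most three times. We determine what can happen without constants. For every $\Gamma$ that is hard in Schaefer's sense, the problem with $k$ occurrences per variable passes from trivial to \NP-complete as $k$ grows, with at most one exceptional value of $k$ in between. At the exceptional value, every complexity in \NP{} is possible: for every $k\ge3$ and every $L\in\NP$, there is a set $\Gamma$ whose problem with $k$ occurrences is polynomial-time Turing equivalent to $L$.

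The equivalence persists for $k$-partitioned 3-connected formulas and, if $k=3$, for planar formulas and for linear 3-connected formulas. Hence, none of these classes has a dichotomy unless $\PP=\NP$. Moreover, the number of occurrences at which unsatisfiable formulas first appear cannot be computed from $\Gamma$.
\end{abstract}

\section{Introduction}

Many hardness proofs start from a variant of \Sat{} in which each variable occurs only a few times. Such a variant is specified by a finite set $\Gamma$ of Boolean relations, called a \emph{language}, and a number $k$. We write $\Sat_k(\Gamma)$ for the problem in which each variable occurs at most $k$ times, and $\Sat_{\mathrm Ek}(\Gamma)$ if it occurs exactly $k$ times. Without such a bound, Schaefer~\cite{Sch} classified all languages: six classes are tractable, and every other language, which we call \emph{hard}, gives an \NP-complete problem.

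With a bound on the occurrences, a long series of papers treats individual languages. Tovey~\cite{Tov} showed that \textsc{3-Sat} is trivial with three occurrences and \NP-complete with four. Kratochv\'il, Savick\'y and Tuza~\cite{KST} found the same jump for every clause size, and Zhang, Peitl and Szeider~\cite{ZPS} extended it to bounds on the occurrences of literals. Moore and Robson~\cite{MR} proved hardness of \textsc{Positive 1-in-3-Sat} with exactly three occurrences, and Darmann and D\"ocker~\cite{DD} did so for \textsc{Not-All-Equal 3-Sat} with exactly four. Recently, D\"ocker, Dorn, Van Santvliet and Willger~\cite{DDVW} classified \textsc{$k$-Partitioned 1-in-3-Sat} for every $k$ and all combinations of planarity, linearity and 3-connectivity. Each of their cases is trivial or \NP-complete.

This raises the question of whether such a classification exists for all languages, and several results point to a positive answer. Dalmau and Ford~\cite{DF} proved that three occurrences are as hard as arbitrarily many if $\Gamma$ contains the constants $\{0\}$ and $\{1\}$. The dichotomy of Cai, Lu and Xia~\cite{CLX} for exact counting holds with three occurrences and needs no constants. For planar formulas without a bound on the occurrences, there is a dichotomy by Dvo\v r\'ak and Kupec~\cite{DK} and Kazda, Kolmogorov and Rol\'inek~\cite{KKR}. However, the general results on the decision problem with few occurrences assume constants or similar relations. This includes the work on two occurrences by Feder~\cite{Fed} and the MIT Hardness Group~\cite{MIT}, and it excludes languages such as \textsc{3-Sat} itself.

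In this paper, we show that the answer is negative for every $k\ge3$, and we locate the failure. The \emph{threshold} $\kappa(\Gamma)$ is the least $k$ for which $\Sat_k(\Gamma)$ has a no-instance. Below the threshold, the problem is trivial. Our first theorem shows that only the threshold itself can be exceptional.

\begin{thm}\label{thm:jump}
Let $\Gamma$ be a hard language and $\kappa=\kappa(\Gamma)$.
\begin{enumerate}[label=(\roman*)]
\item For every $k>\kappa$, $\Sat_k(\Gamma)$ is \NP-complete.
\item If $\kappa\ge3$ and $\Sat_\kappa(\Gamma)$ is not \NP-complete, then every relation of $\Gamma$ that excludes a tuple has arity at least $\kappa$. Moreover, $\Gamma$ then simulates not-all-equal constraints on $\kappa$ literals without increasing the number of occurrences beyond $\kappa$.
\item For every $k\ge3$, $\Sat_k(\Gamma)$ and $\Sat_{\mathrm Ek}(\Gamma)$ are polynomial-time equivalent.
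\end{enumerate}
\end{thm}

Our main theorem shows that the complexity at the threshold is arbitrary.

\begin{thm}\label{thm:main}
For every $k\ge3$ and every $L\in\NP$, there is a language $\Gamma$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every $\Gamma$-formula with at most $k-1$ occurrences per variable is satisfiable.
\item Satisfiability of $\Gamma$-formulas with at most $k$ occurrences per variable can be decided in polynomial time with non-adaptive queries to $L$.
\item There is a polynomial-time many-one reduction from $L$ to $\Sat_{\mathrm Ek}(\Gamma)$ that produces $k$-partitioned 3-connected formulas.
\item If $k=3$, there is also such a reduction that produces linear 3-connected formulas, and one that produces planar formulas.
\end{enumerate}
\end{thm}

Parts (i) and (ii) allow a variable to be repeated inside a constraint, whereas the reductions never do this. So the theorem holds under both conventions that are in use.

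\begin{cor}\label{cor:main}
Let $k\ge3$.
\begin{enumerate}[label=(\roman*)]
\item If $\PP\ne\NP$, there is a language $\Gamma$ for which $\Sat_k(\Gamma)$ and $\Sat_{\mathrm Ek}(\Gamma)$ are neither in \PP{} nor \NP-complete. The same holds on each class of formulas in Theorem~\ref{thm:main}(iii) and (iv).
\item It is undecidable whether a given language $\Gamma$ satisfies $\kappa(\Gamma)\le k$.
\item If $\PP\ne\NP$, it is undecidable whether $\Sat_k(\Gamma)$ is in \PP, and whether it is \NP-complete.
\end{enumerate}
\end{cor}

The difficulty lies in Theorem~\ref{thm:main}(ii). An input formula may connect the Boolean variables of our relations in any way, and a single gadget that enforces both constants would make the problem \NP-complete. In addition, by Theorem~\ref{thm:jump}(ii), the input can always simulate not-all-equal constraints. We therefore cannot arrange that all unintended formulas are satisfiable. Instead, we show that their unsatisfiable parts can be found with the algorithm for even directed cycles~\cite{RST,McC}. Together with the answers of $L$, these parts decide the formula through a bipartite matching.

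Several ingredients are known. The idea of splitting a variable of an unsatisfiable formula is from~\cite{KST}, and the first case of Lemma~\ref{lem:copy} is essentially the result of~\cite{DF} (see also Dyer, Goldberg, Jalsenius and Richerby~\cite{DGJR}). The link between not-all-equal constraints and even cycles goes back to Seymour~\cite{Sey} (see also Kullmann~\cite{Kul}). Feder and Vardi~\cite{FV} and Naor and Stockmeyer~\cite{NS} encoded computations by local conditions to rule out dichotomies and to prove undecidability in other settings.

Section~\ref{sec:jump} proves Theorem~\ref{thm:jump}. In Section~\ref{sec:tiles}, we encode $L$ by networks of tiles over a large alphabet. Section~\ref{sec:boolean} turns the tiles into Boolean relations and gives the algorithm. Section~\ref{sec:structure} adds the structural properties and completes the proofs.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. All relations are non-empty. A \emph{$\Gamma$-formula} is a list of constraints $R(x_1,\dots,x_r)$ with $R\in\Gamma$. The argument places of a constraint are its \emph{slots}. The \emph{degree} of a variable is the number of slots that it fills, and the degree of a formula is the largest degree of its variables. A formula is \emph{simple} if no variable fills two slots of one constraint.

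\begin{center}
\begin{tabularx}{\columnwidth}{@{}lX@{}}
\toprule
\multicolumn{2}{@{}c@{}}{$\Sat_k(\Gamma)$ and $\Sat_{\mathrm Ek}(\Gamma)$}\\
\midrule
\bfseries Input: & A simple $\Gamma$-formula in which every variable has degree at most $k$ and exactly $k$, respectively.\\
\bfseries Question: & Does some assignment of values in $\{0,1\}$ satisfy all constraints?\\
\bottomrule
\end{tabularx}
\end{center}

A formula is \emph{connected}, \emph{3-connected} or \emph{planar} if its bipartite incidence graph is. It is \emph{linear} if it is simple and any two constraints share at most one variable. Following~\cite{DDVW}, it is \emph{$k$-partitioned} if its constraints can be divided into $k$ classes such that every variable fills exactly one slot in each class. An \emph{$\NAE_k$ constraint} demands that $k$ literals are not all equal. We regard each sign pattern as a separate relation.

A language is hard if it is not $0$-valid, $1$-valid, Horn, dual Horn, bijunctive or affine. Here, Horn means that each relation is closed under coordinatewise conjunction. A hard language has $2\le\kappa(\Gamma)<\infty$. Indeed, formulas of degree one are satisfiable. On the other hand, if $r$ is the largest arity, then the list of all simple constraints on $2r$ variables is unsatisfiable, since $r$ variables receive the same value.

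Besides Hall's theorem, we use the following results.
\begin{description}
\item[Haxell's theorem~\cite{Hax}.] Given disjoint sets of at least $2\Delta$ vertices each in a graph of maximum degree at most $\Delta$, where $\Delta\ge1$, one can choose one vertex from each set so that the chosen vertices are independent.
\item[Local lemma~\cite{AS}.] Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but $d$ others. If $\mathrm e p(d+1)\le1$, then with positive probability none of them occurs.
\item[McDiarmid's inequality~\cite{McD}.] If a function $\varphi$ of independent random variables changes by at most $c_z$ when the variable with index $z$ is changed, then $\Pr[|\varphi-\mathbb E\varphi|>\eta]\le2\exp(-2\eta^2/\sum_zc_z^2)$.
\item[Even cycles~\cite{RST,McC}.] One can decide in polynomial time whether a digraph has a directed cycle of even length.
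\end{description}

\section{Hardness above the Threshold}\label{sec:jump}

\subsection{Gadgets}

Either of the following two gadgets allows us to copy variables.

\paragraph{Constant gadget} This is a satisfiable simple formula of degree at most $k$ with two variables of degree less than $k$, one forced to be $0$ and the other forced to be $1$.

\paragraph{Inverter} This is a simple formula of degree at most $k$ with two variables $y,z$ whose pairs of values in the solutions are exactly $(0,1)$ and $(1,0)$. It is \emph{loose} if $\deg y+\deg z<k$.

\begin{lem}\label{lem:copy}
Let $\Gamma$ be hard and $k\ge3$. If $\Gamma$ has a constant gadget or a loose inverter, then $\Sat_k(\Gamma)$ is \NP-complete.
\end{lem}

\begin{proof}
By Schaefer's theorem, it suffices to construct arbitrarily many variables of degree less than $k$ that are forced to be equal and can take both values. Given a loose inverter, we form a chain of copies, identifying $z$ of each copy with $y$ of the next, and use every second variable of the chain.

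Given a constant gadget, we can fix any slot to a constant by using a fresh copy of the gadget. Take a relation $R\in\Gamma$ that is not Horn. Then there are a tuple $t\in R$ and a coordinate $i$, not constant on $R$, such that $t_i=1$ and changing $t_i$ to $0$ leaves $R$. Choose $s\in R$ with $s_i=0$ at minimum Hamming distance from $t$. It differs from $t$ in some coordinate $j\ne i$. Fix all coordinates in which $s$ and $t$ agree, and fill the others with fresh variables. The relation defined on the coordinates $(i,j)$ contains $(1,t_j)$ and $(0,1-t_j)$, but not $(0,t_j)$, by minimality. So it is an equality, an implication, a disequality or OR. Dually, we obtain an equality, an implication, a disequality or NAND.

Two disequalities in series give an equality, and OR followed by NAND gives an implication. Hence, we have an equality or an implication whose two ends have degree one. A directed cycle of copies yields the required variables, each of degree two.
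\end{proof}

\subsection{Proof of Theorem~\ref{thm:jump}}

\begin{proof}[Proof of (i) and (ii)]
To \emph{split} a variable is to distribute its slots between two new variables $y,z$, each receiving at least one. Start with an unsatisfiable simple formula of degree $\kappa$ and split variables as long as it stays unsatisfiable. The resulting formula has a variable $x$ of degree $d$ with $2\le d\le\kappa$. Every split of $x$ gives a satisfiable formula in which $y\ne z$ is forced and $\deg y+\deg z=d$. This is a constant gadget for all $k\ge\kappa$, or an inverter that is loose for all $k>d$. Lemma~\ref{lem:copy} gives (i).

Under the assumptions of (ii), it follows that $d=\kappa$ and that every split of $x$ gives an inverter. So if we give each slot of $x$ its own variable, these $\kappa$ variables of degree one can take exactly the non-constant tuples of values. Consider an inverter with $\deg y=\kappa-1$ and $\deg z=1$. Identifying $y$ with a variable of degree one produces a negated copy of that variable, again of degree one. With one or two inverters per slot, we can thus simulate any constraint on arbitrary literals, repetitions included, by a simple formula of degree at most $\kappa$. In particular, we can simulate all $\NAE_\kappa$ constraints.

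Suppose that some $R\in\Gamma$ of arity $r<\kappa$ excludes a tuple $t$. Simulate $R$ on $r$ literals of a single variable $v$, with signs such that $v=0$ gives $t$. If the result is satisfiable, it forces $v=1$, and the opposite signs force $v=0$. This gives a constant gadget. Otherwise, split off the slots of $v$ one at a time until the formula becomes satisfiable, which happens because $R$ is non-empty. The last split gives a constant gadget or a loose inverter. Both cases contradict Lemma~\ref{lem:copy}.
\end{proof}

\begin{proof}[Proof of (iii)]
Some $R\in\Gamma$ has a coordinate that is not constant on $R$. Let $H(x_1,\dots,x_k)$ consist of $k$ constraints $R$ that have $x_1,\dots,x_k$ in this coordinate and share the same fresh variables in all other coordinates. The fresh variables have degree $k$. Either $H$ allows all values of $x_1,\dots,x_k$, or it allows exactly the two constant tuples.

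In the first case, take $k$ disjoint copies of an instance of $\Sat_k(\Gamma)$. For each variable, apply $H$ to its $k$ copies until they have degree $k$.

In the second case, both problems are \NP-complete. Take any $\Gamma$-formula and repeat each constraint $k$ times. Replace a variable of degree $mk$ with a cyclic sequence $v_0,\dots,v_{(m+1)k-1}$. Apply $H$ to every interval of length $k$, except for those that start at $0,k,\dots,(m-1)k$. The intervals that start at indices congruent to $1$ or $2$ modulo $k$ already force all $v_i$ to be equal. Exactly the variables $v_0,\dots,v_{mk-1}$ lack one occurrence, and they take over the original slots.
\end{proof}

\section{Networks of Tiles}\label{sec:tiles}

From now on, $k\ge3$ and $L\in\NP$ are fixed. We first encode $L$ in a model with a large alphabet in which only the intended kinds of connections exist.

\begin{defi}
A \emph{tile system} consists of finite sets of \emph{sorts}, \emph{messages} and \emph{tile types}. We denote the set of messages by $D$. A type $t$ has a non-empty list of \emph{ports}, each with a sort and a \emph{role} in $[k]$, and a relation $Q_t$ on $D$ with one coordinate per port.

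A \emph{network} is a finite set of typed tiles together with pairwise disjoint \emph{links}. A link is a $k$-tuple of ports of one sort that have the roles $1,\dots,k$. A port in no link is \emph{open}, and a network without open ports is \emph{closed}. A \emph{solution} assigns a message to every link such that every tile without an open port satisfies the relation of its type. The system is \emph{forgiving} if every connected network with an open port has a solution.
\end{defi}

\subsection{Gadgets}

\paragraph{Machine} There are a polynomial $p$ and a nondeterministic one-tape machine $A$ with the following properties on non-empty inputs $w\in\{0,1\}^*$ whose first and last cells are marked. The head never leaves the input. All computations halt after the same number $\tau(w)$ of steps, which is polynomial in $|w|$. Finally, $A$ accepts $w$ unless $w=x10^m$ with $m\ge p(|x|)$ and $x\notin L$. This is standard: the padding provides room to guess and verify a certificate, and equal running times are obtained by working in full sweeps that are counted on a separate track.

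\paragraph{Main tiles and dummy tiles} The type of a \emph{main tile} consists of two binary flags, \emph{floor} and \emph{wall}, and a letter in $\{0,1\}$. A main tile with both flags set is a \emph{root}. A main tile has an east port and a north port of role $1$, and a west port and a south port of role $2$. The sort of the east and west ports is (horizontal, floor flag), and the sort of the other two is (vertical, wall flag). For every sort and every role $j\ge3$, there is a \emph{dummy tile} with a single port that allows all messages.

In a closed network, each main tile $u$ has an east neighbor $e(u)$ and a north neighbor $n(u)$. The maps $e$ and $n$ are permutations. The floor flag is invariant under $e$, and the wall flag is invariant under $n$. Every message has a \emph{mode}, test or run, and a main tile requires that its four messages have the same mode.

\paragraph{Test mode} A message consists of a value in $\mathbb Z_3$ and a subset of two tokens, called \emph{first} and \emph{second}. A main tile imposes the following rules.
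\begin{enumerate}[label=(T\arabic*)]
\item If the west link has the first token, then the north link has the second. If the south link has the first token, then the east link has the second.
\item The west and south links do not both have the second token.
\item The \emph{charge} is the sum of the east and north values minus the sum of the west and south values. It is $\pm1$ at a root and $0$ elsewhere. A tile is \emph{exempt} from this rule if its east and north links both have the first token.
\end{enumerate}

\paragraph{Run mode} We use the usual tableau of a computation. Each main tile chooses the content of a tape cell, including the state and the next transition if the head is there. The messages tell a tile the contents and wall flags of its horizontal neighbors and of the three tiles below it. A wall tile is the first cell of its row, and a tile whose east neighbor is a wall tile is the last. A floor tile holds its letter as in an initial configuration of $A$. Every other tile holds the content that results in one step from the cells below it, where halting configurations repeat. No tile may hold the rejecting state.

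\subsection{Solving networks}

\begin{lem}\label{lem:test}
The tile system is forgiving. A closed connected network has no solution in test mode if and only if it has exactly one root and $en=ne$.
\end{lem}

\begin{proof}
Using a spanning tree, we can realize any charges with sum zero on a connected network. If there is an open port, then either the network is a single dummy tile or an unconstrained main tile can balance the charges. No tokens are needed.

Now let the network be closed. If the number of roots is not one, we can choose charges $\pm1$ with sum zero modulo $3$. If $n(e(u))\ne e(n(u))$ for some $u$, put the first token on the east and north links of $u$. Put the second token on the north link of $e(u)$ and on the east link of $n(u)$. Then (T1) and (T2) hold, and the exempt tile $u$ can balance the charges. Conversely, if $en=ne$, then (T1) and (T2) imply that no tile is exempt. Since the charges sum to zero, exactly one root is then impossible.
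\end{proof}

\begin{pro}\label{pro:tiles}
Whether a closed connected network has a solution can be decided in polynomial time with at most one query to $L$. Conversely, from a word $x$ one can compute in polynomial time a closed network that has a solution if and only if $x\in L$. Its main tiles form a torus $\mathbb Z_a\times\mathbb Z_b$ with even $a,b\ge4$.
\end{pro}

\begin{proof}
All links of a closed connected network have the same mode. By Lemma~\ref{lem:test}, we may assume that there is a unique root $o$ and that $en=ne$. The group generated by $e$ and $n$ is abelian and transitive, so it acts regularly. If $e^i(o)=n^j(o)$, then this tile has both flags and equals $o$. Hence, the main tiles form a torus $\mathbb Z_a\times\mathbb Z_b$ with $o=(0,0)$. As the root is unique, row $0$ is the only floor row and column $0$ is the only wall column.

Let $w$ be the word on the floor. A solution in run mode exists if and only if some computation of $A$ on $w$ has not rejected after $b-1$ steps. This holds if and only if $b\le\tau(w)$ or $A$ accepts $w$. We obtain $\tau(w)$ by simulating one computation, and acceptance takes at most one query.

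For the converse, choose $w=x10^m$ of even length $a\ge4$ with $m\ge p(|x|)$, and an even $b\ge4$ with $b>\tau(w)$.
\end{proof}

\section{From Tiles to Boolean Relations}\label{sec:boolean}

We now replace every port with $N$ Boolean slots. The intended way to realize a link is to fill its $k$ ports with the same $N$ variables. We design the relations so that a tile is released from its relation $Q_t$ whenever one of its ports is connected in an essentially different way.

\subsection{Gadgets}

Let $h$ be a sufficiently large integer, depending only on $k$ and the tile system, and set
\[
\ell=4k^2h,\qquad M=6k^2\ell^2,\qquad N=M\ell,\qquad W=40k\ell M .
\]
We divide the $N$ positions of a port into $M$ \emph{segments} of length $\ell$. The \emph{labels} are the messages and $k$ \emph{stars}, so that they form the set $\Sigma=D\cup\{\star_1,\dots,\star_k\}$. Below, we fix two functions
\[
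F(\sigma,a,\cdot)\colon\{0,1\}^\ell\to[k]\times[W],\qquad G(\sigma,\cdot)\colon\{0,1\}^N\to\Sigma,
\]
where $\sigma$ ranges over the sorts and $a$ over $[M]$.

\paragraph{Port gadget} Let $w\in\{0,1\}^N$ be the string at a port of sort $\sigma$. The \emph{tag} of its $a$-th segment $w^a$ is $F(\sigma,a,w^a)$. If three segments have the same tag, then $\lab(w)=\{G(\sigma,w)\}$. Otherwise, $\lab(w)$ is the set of all $\star_j$ such that two segments have the same tag and its first coordinate is $j$. A port of role $j$ is \emph{safe} if $\star_j\notin\lab(w)$. It is \emph{wild} if it is safe and $\lab(w)$ contains a star.

\paragraph{Tile gadget} The relation $R_t$ of a type $t$ has $N$ slots for each port. It holds if all ports are safe and one of the following conditions is met:
\begin{itemize}
\item some port is wild;
\item every label set consists of a single message, and these messages satisfy $Q_t$.
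\end{itemize}
Let $\Gamma_0$ be the set of all relations $R_t$.

\medskip
We call a link \emph{sealed} under an assignment if its $k$ ports carry the same string. If all ports of a sealed link are safe, then their common label set contains no star, since $\star_j$ is forbidden by role $j$.

The functions $F$ and $G$ have to behave like random functions on all small configurations. Consider independent uniformly random bits. A \emph{query} is an argument of $F$ or $G$ whose string consists of constants and literals of these bits, with at least $h$ different bits appearing. An \emph{experiment} is a list of at most $4k$ queries. Its \emph{outcome} records which queries evaluate to the same string, and the value of $F$ or $G$ at each query. We write $\Pr$ for probabilities over the bits, and $\Pr^*$ if $F$ and $G$ are also chosen uniformly at random.

\begin{lem}\label{lem:random}
For large $h$, there are $F$ and $G$ such that $|\Pr[E]-\Pr^*[E]|\le2^{-h/4}$ for every experiment and every set $E$ of outcomes.
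\end{lem}

\begin{proof}
Fix an experiment and $E$, and regard $\Pr[E]$ as a function of the values of $F$ and $G$. Changing the value at an argument $z$ changes it by at most the probability $c_z$ that some query evaluates to $z$. We have $c_z\le4k2^{-h}$ and $\sum_zc_z\le4k$, so $\sum_zc_z^2\le16k^22^{-h}$. By McDiarmid's inequality, the claim fails for this pair with probability at most $2\exp(-2^{h/2}/(8k^2))$. Up to renaming bits, there are $2^{\operatorname{poly}(h)}$ experiments, each with $\operatorname{poly}(h)$ outcomes. A union bound completes the proof.
\end{proof}

We fix such $F$ and $G$. They can be found by exhaustive search, and all lower bounds on $h$ in this section are explicit. So $\Gamma_0$ is computable from the tile system.

\begin{lem}\label{lem:link}
Let the ports of a link carry strings $w_1,\dots,w_k$, and let $I\subseteq[N]$ contain at least $h$ positions in each of three segments. By complementing a suitable subset of $I$ in all $k$ strings simultaneously, we can achieve the following. If the link is sealed, all label sets equal $\{d\}$ for a prescribed message $d$. Otherwise, all $k$ ports are wild.
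\end{lem}

\begin{proof}
Group the roles according to their strings. Simultaneous complementation preserves the groups. If there is one group, give it the target $d$. Otherwise, give each group the target $\star_j$ for some role $j$ outside the group.

Complement a uniformly random subset of $I$. Under $\Pr^*$, with probability at least $(kW)^{-3k}|\Sigma|^{-k}$, the three segments have tag $(1,1)$ in all strings and $G$ maps every string to its target. This exceeds $2^{-h/4}$ for large $h$. By Lemma~\ref{lem:random}, the event also has positive probability for our $F$ and $G$.
\end{proof}

\subsection{Not-all-equal formulas}

Consider a formula of $\NAE_k$ constraints of degree at most $k$, not necessarily simple. By Hall's theorem, we can let each constraint \emph{own} one of its variables so that no variable is owned twice. A variable that no constraint owns is a \emph{source}. We draw an arc from each owned variable $x$ to every other variable $y$ of the constraint that owns it. If we let $x$ \emph{point} to $y$, then we set $x$ to $y$ or $\neg y$, whichever makes a literal of $x$ differ from a literal of $y$ in this constraint. So if every variable reaches a source, then pointing along shortest paths extends any values of the sources to a solution.

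\begin{lem}\label{lem:nae}
Let a connected formula of $\NAE_k$ constraints have degree at most $k$.
\begin{enumerate}[label=(\roman*)]
\item If some variable has degree less than $k$, then for every choice of owners, every variable reaches a source. In particular, the formula is satisfiable.
\item If all variables have degree $k$, then deleting any one constraint leaves a satisfiable formula. Satisfiability of the whole formula can be decided in polynomial time.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be the set of variables reachable from some variable, and suppose that $Y$ contains no source. The $|Y|$ constraints that own these variables have all their $k|Y|$ slots in $Y$. Thus, the variables in $Y$ have degree $k$ and no further slots, and by connectivity $Y$ contains all variables. This proves (i). The first claim of (ii) follows by applying (i) to each component that remains after the deletion.

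In case (ii), there are no sources, so the argument also shows that the digraph is strongly connected. For each constraint, fix one slot of the variable $x$ that it owns. Each other slot, filled by a variable $y$, yields an arc from $x$ to $y$, now with loops and parallel arcs allowed. Give this arc the weight $b\in\{0,1\}$ for which the two literals differ exactly if $x\oplus y=b$. An assignment is a solution if and only if every variable has an outgoing arc whose equation holds. In that case, following such arcs leads to a cycle of even weight. Conversely, the equations on a cycle of even weight can be satisfied, and all other variables can point towards the cycle. Replacing arcs of weight $0$ and $1$ with paths of length $2$ and $3$ gives an instance of the even cycle problem.
\end{proof}

\subsection{Recovering a network}

Let $\Phi$ be a formula of degree at most $k$, not necessarily simple, that consists of constraints from $\Gamma_0$ and $\NAE_k$ constraints. We regard the former as tiles and create links between them one at a time. At the same time, we maintain a formula $\cN$ of $\NAE_k$ constraints on all variables of $\Phi$. Initially, all ports are open and $\cN$ consists of the $\NAE_k$ constraints of $\Phi$. A slot of an open port is an \emph{open slot}. It belongs to the component of $\cN$ that contains its variable, where isolated variables count as components.

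Let $\lambda$ be a $k$-tuple of open ports of one sort with the roles $1,\dots,k$. A position $i\in[N]$ is \emph{private} for $\lambda$ if the $i$-th slots of these $k$ ports are precisely the open slots of one component of $\cN$. The tuple is \emph{ready} if three segments contain at least $h$ private positions each.

As long as there is a ready tuple $\lambda$, we make it a link. For each $i\in[N]$, we then add to $\cN$ the \emph{link constraint} which says that the $i$-th slots of the ports of $\lambda$ are not all equal. This procedure takes polynomial time. Throughout, the degree of a variable in $\cN$ plus the number of its open slots is at most $k$. Link constraints are bookkeeping, and a solution of $\Phi$ may violate them. A link is sealed exactly if all its link constraints are violated.

From now on, $\cN$ and the network refer to the final state, in which no tuple is ready.

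\subsection{Open ports}

Let $\cN^\circ$ be the union of the components of $\cN$ that have an open slot. We show that $\cN^\circ$ has a solution under which all open ports are wild. The first step extracts many independent bits from $\cN^\circ$.

\begin{lem}\label{lem:bits}
There is a set $S$ of bits and a substitution of a constant or a literal of a bit for every variable of $\cN^\circ$ such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item Every assignment to $S$ satisfies $\cN^\circ$.
\item Every bit appears in at most $k$ open slots. If it appears in exactly $k$, then these are precisely the open slots of one component of $\cN$.
\item Every segment of an open port contains at least $2h$ different bits.
\end{enumerate}
\end{lem}

\begin{proof}
Divide every open segment into $4kh$ groups of $k$ slots. By Hall's theorem, we can assign distinct variables to all constraints of $\cN^\circ$ and all groups, each receiving one of its own variables. We let the constraints own their variables. Then every open segment has been assigned $4kh$ sources, and by Lemma~\ref{lem:nae}(i) every variable reaches a source.

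Let $\operatorname{src}(x)$ be the set of sources that $x$ reaches. For a source $s$, let $X_s=\{x\mid\operatorname{src}(x)=\{s\}\}$. No arc leaves $X_s$. So the $|X_s|-1$ constraints that own variables of $X_s$ have all their slots in $X_s$, and the variables of $X_s$ fill at most $k$ \emph{further slots}, counting both open slots and slots of other constraints of $\cN$.

Consider the inclusion-minimal sets among all sets $\operatorname{src}(x)$ of size at least two. We claim that a source $s$ lies in at most $k$ of them. Let $B=\operatorname{src}(x)$ be such a set with $s\in B$, and let $y$ be the last variable outside $X_s$ on a path from $x$ to $s$. By minimality, $\operatorname{src}(y)=B$. The constraint that owns $y$ contains one of the further slots of $X_s$. Different sets $B$ give different constraints, which proves the claim.

For each minimal set, join two of its elements by an edge. This gives a graph on the sources with maximum degree at most $k$. Divide the sources assigned to each open segment into $2h$ sets of size $2k$, and let $S$ be an independent set obtained from Haxell's theorem for all these sets.

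Every variable $x$ outside $\bigcup_{s\in S}X_s$ reaches a source outside $S$. This is clear if $|\operatorname{src}(x)|=1$, and otherwise $\operatorname{src}(x)$ contains both ends of an edge. A path to such a source avoids $\bigcup_{s\in S}X_s$. Set the sources outside $S$ to $0$, and let these variables point along shortest paths towards them. They become constants. For $s\in S$, let the other variables of $X_s$ point along shortest paths towards $s$. They become literals of $s$.

Now (i) and (iii) hold by construction. The bit $s$ appears only in $X_s$, and hence in at most $k$ open slots. If it appears in $k$ of them, then no other constraint of $\cN$ meets $X_s$, so $X_s$ is a component. This gives (ii).
\end{proof}

\begin{lem}\label{lem:wild}
There is a solution of $\cN^\circ$ under which every open port is wild.
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:bits} and choose values for the bits. All ports in this proof are open, and $(p,a)$ denotes the $a$-th segment of port $p$.

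\emph{Step 1: Distant segments.} Call two segments adjacent if they share a bit. A segment has at most $k\ell$ neighbors, so at most $k^2\ell^2$ other segments lie within distance two of it. Divide the segments of each port into three sets of size $2k^2\ell^2$. By Haxell's theorem, we can select three segments of each port such that no segment, selected or not, shares bits with two selected segments.

\emph{Step 2: A missing role.} In each segment $(p,a)$, mark $2h$ positions that carry different bits. A port $q$ of the same sort is a \emph{twin of $p$ at $a$} if it carries the same literal as $p$ at all but at most $h/k$ of these positions. In particular, $p$ is its own twin. We claim that there are two selected segments $(p,a_p)$, $(p,a'_p)$ and a role $j_p$ such that
\begin{equation}\label{eq:role}
\text{no port of role $j_p$ is a twin of $p$ both at $a_p$ and at $a'_p$.}
\end{equation}
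This is clear if some role has no twin at one of the three selected segments. Otherwise, for each of them choose a tuple $\lambda$ of twins with the roles $1,\dots,k$. At $h$ or more marked positions, all ports of $\lambda$ carry the same bit as $p$. By Lemma~\ref{lem:bits}(ii), these positions are private for $\lambda$, and their bits appear in no other port. Every twin at this segment agrees with $p$ at more than $h$ of the $2h$ marked positions, so it carries one of these bits and belongs to $\lambda$. Since no tuple is ready, two of the three tuples differ in some role. These two segments and this role satisfy~\eqref{eq:role}.

We call $(p,a_p)$ and $(p,a'_p)$ the \emph{control segments} of $p$. Note that $j_p$ is not the role of $p$.

We need two estimates for uniformly random bits. Two segments that share no bit carry the same string with probability at most $2^{-2h}$. If $q$ has the sort of $p$ but is not a twin at $a$, then $(q,a)$ and $(p,a)$ carry the same string with probability at most $2^{-h/(2k)}$. Indeed, equality then requires more than $h/k$ non-trivial linear equations. Each involves a different marked bit and at most one further bit, so the system is inconsistent or has rank at least $h/(2k)$.

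\emph{Step 3: The random assignment.} Let $A_p$ be the event that the two control segments of $p$ have the same tag and that its first coordinate is $j_p$. We have $\Pr^*[A_p]=\rho:=1/(k^2W)$, so $\Pr[A_p]\ge\rho-2^{-h/4}>0$. The bits in the control segments of $p$ form its \emph{zone}, and the zones are pairwise disjoint. Independently for each $p$, choose the bits of its zone uniformly subject to $A_p$. Choose all other bits uniformly and independently.

For a port $q$ and distinct $c,c'\in[M]$, call $(q,c),(q,c')$ a \emph{harmless copy} if there is a port $p$ of the same sort such that
\begin{itemize}
\item $\{c,c'\}=\{a_p,a'_p\}$, and $j_p$ is not the role of $q$;
\item for both $a\in\{c,c'\}$, the segments $(q,a)$ and $(p,a)$ share a bit and carry the same string.
\end{itemize}
Let $B_{q,c,c'}$ be the event that $(q,c)$ and $(q,c')$ have the same tag without being a harmless copy.

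Suppose that none of these events occurs. Since a segment shares bits with at most one control segment, it lies in at most one harmless copy. Hence, no port has three equal tags. By $A_q$, the label set of $q$ contains a star, and each of its stars comes from a harmless copy. So every port $q$ is wild.

\emph{Step 4: The probability of $B=B_{q,c,c'}$.} Let $P$ be the set of ports that have a control segment sharing a bit with $(q,c)$ or $(q,c')$. Then $|P|\le2$, and the probability of $B$ under the distribution of Step~3 is
\begin{equation}\label{eq:cond}
\Pr\Bigl[B\cap\bigcap_{p\in P}A_p\Bigr]\Big/\prod_{p\in P}\Pr[A_p].
\end{equation}
The event in the numerator concerns an experiment with at most six queries. We bound it under $\Pr^*$, revealing the bits first.

We call it an \emph{accident} if two of these segments carry the same string although they share no bit. We also call it an accident if, for some $p\in P$ of the sort of $q$ and some $a\in\{c,c'\}\cap\{a_p,a'_p\}$, the segments $(q,a)$ and $(p,a)$ carry the same string although $q$ is not a twin of $p$ at $a$. By Step~2, an accident has probability $2^{-\Omega(h)}$.

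Fix bits without an accident. The control segments then give distinct arguments of $F$, so all $A_p$ with $p\in P$ hold with probability $\rho^{|P|}$. The arguments given by $(q,c)$ and $(q,c')$ are distinct because $c\ne c'$. Conditioned on the events $A_p$, there are three cases.
\begin{itemize}
\item One of the two arguments differs from those of all control segments in the experiment. Then the two tags agree with probability $1/(kW)$.
\item The two arguments are those of control segments of two different ports. Then the second coordinates of the tags are independent and uniform, and the tags agree with probability at most $1/W$.
\item They are the arguments of the two control segments of one port $p$. As there is no accident, corresponding segments share bits, and $q$ is a twin of $p$ at both. By~\eqref{eq:role}, we have a harmless copy, so $B$ does not occur.
\end{itemize}
By Lemma~\ref{lem:random}, the numerator of~\eqref{eq:cond} is at most $\rho^{|P|}/W+2^{-\Omega(h)}$. Since $W$ and $1/\rho$ are polynomial in $h$, the quotient is at most $2/W$ for large $h$.

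\emph{Step 5: The local lemma.} The event $B$ is determined by the bits of its two segments and of at most two zones, that is, by at most $6\ell$ bits. Another event can involve one of the same independent choices only if one of its two segments contains one of these bits. Each bit lies in at most $k$ segments, and each segment belongs to fewer than $M$ events. So at most $6k\ell M$ events, including $B$ itself, are of this kind. As $\mathrm e\cdot(2/W)\cdot6k\ell M<1$, the local lemma applies.
\end{proof}

\subsection{The algorithm}

A \emph{core} is an unsatisfiable component of $\cN$. By Lemma~\ref{lem:nae}, all variables of a core have degree $k$ in $\cN$, so it has no open slot. A component of the network is \emph{bad} if it has no solution. Since the tile system is forgiving, bad components are closed.

\begin{pro}\label{pro:sdr}
The formula $\Phi$ is satisfiable if and only if every core and every bad component can be given one of its own link constraints as a representative, such that all representatives are distinct.
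\end{pro}

\begin{proof}
First, take a solution of $\Phi$. Each core contains a violated constraint, which must be a link constraint, and we choose it as the representative. If all links of a bad component were sealed, then none of its ports would be wild, and the labels would form a solution of this component. So each bad component has a satisfied link constraint, which we choose. These representatives are distinct.

Second, suppose that distinct representatives exist. By Lemmas~\ref{lem:nae}(ii) and~\ref{lem:wild}, there is an assignment that makes all open ports wild and satisfies all constraints of $\cN$ except for the representatives of the cores. In particular, it satisfies the $\NAE_k$ constraints of $\Phi$, and every bad component has an unsealed link.

Delete all unsealed links from the network. Each resulting component either has an open port or is an original component that is not bad. In both cases it has a solution. This prescribes a message for every sealed link.

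Now process the links in the reverse order of their creation. Let $\lambda$ be the current link, and let $i$ be a position that was private for $\lambda$ when it was created. The corresponding component of $\cN$ has had no open slots since then, so its variables also form a component of the final $\cN$. Complementing all of them does not change the truth value of any constraint of $\cN$. In the ports of $\lambda$, it complements exactly position $i$. It does not affect the links created later or the ports that remain open, because all their slots were open when $\lambda$ was created. Hence, by Lemma~\ref{lem:link}, we can give $\lambda$ its prescribed message if it is sealed, and make its ports wild otherwise, without undoing earlier work.

In the end, all ports are safe. A tile with a port that is open or in an unsealed link has a wild port. Every other tile receives messages that satisfy its relation $Q_t$. So $\Phi$ is satisfied.
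\end{proof}

\begin{cor}\label{cor:upper}
Satisfiability of $\Phi$ can be decided in polynomial time with non-adaptive queries to $L$. If $\Phi$ has degree at most $k-1$, then it is satisfiable.
\end{cor}

\begin{proof}
We find the cores by Lemma~\ref{lem:nae} and the bad components by Proposition~\ref{pro:tiles}. The condition of Proposition~\ref{pro:sdr} is then a bipartite matching problem. If the degree is at most $k-1$, there are no cores, and each bad component can choose any of its link constraints.
\end{proof}

\section{Hardness under Structural Constraints}\label{sec:structure}

Let $\Gamma$ consist of the $\NAE_k$ relations and all Cartesian products of at most twelve relations of $\Gamma_0$, including $\Gamma_0$ itself. \emph{Merging} constraints means replacing them with their product. Since a product can be split into its factors without changing any degree, Corollary~\ref{cor:upper} proves parts (i) and (ii) of Theorem~\ref{thm:main}.

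Given a word $x$, take the torus network from Proposition~\ref{pro:tiles}. Let $\Phi_x$ be the $\Gamma_0$-formula in which the $k$ ports of each link are filled with the same $N$ new variables. It is simple, and every variable has degree $k$. All links are sealed under every assignment, so a solution of $\Phi_x$ gives a solution of the network. The converse follows from Lemma~\ref{lem:link} with $I=[N]$. Thus, $\Phi_x$ is satisfiable if and only if $x\in L$.

\subsection{Gadgets}

For $k=3$, we use two gadgets that simulate a variable. Each has three \emph{outputs} of degree two, and its other variables have degree three. In both, the outputs are forced to be equal and can take either value.

\paragraph{Fano gadget} The variables are the seven points of the Fano plane, and there is a positive $\NAE_3$ constraint for each line except one. The outputs are the points of the omitted line. The Fano plane is not 2-colorable, so the outputs are equal in every solution. Giving the outputs one value and the other four points the opposite value is a solution.

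\paragraph{Cube gadget} The constraints are $\NAE_3(v,y_1,\neg y_2)$, $\NAE_3(v,y_2,\neg y_3)$ and $\NAE_3(v,y_3,\neg y_1)$, with outputs $y_1,y_2,y_3$. For $v=1$, they form a cycle of implications between the outputs, and for $v=0$, they form the reverse cycle. The incidence graph is the cube minus a vertex.

\subsection{Reductions}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
For every main tile $u$ of $\Phi_x$ and every role $j\ge3$, merge the dummy tiles of role $j$ on the east and north links of $u$. The torus has even sides, so a checkerboard coloring divides the main tiles into two classes. The merged tiles of role $j$ form the $j$-th class. This makes the formula $k$-partitioned.

Delete any two vertices of the incidence graph. The remaining main tiles are still connected to each other, because the torus grid is 3-connected and every link keeps a variable. A merged tile meets all variables of two links, and these links meet three different main tiles. So each remaining merged tile is connected to a remaining main tile. Finally, each variable keeps one of its $k\ge3$ neighbors. Hence, the formula is 3-connected.
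\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
\emph{Linearity.} In the formula just constructed, replace every variable with a Fano gadget whose outputs take over its three slots. The old constraints become pairwise disjoint, and each contains at most one variable of any gadget. Two lines of a gadget share one point. So the formula is linear.

Each replacement deletes a vertex of degree three from the current incidence graph and from the Heawood graph, and joins the two remainders by three disjoint edges. Both graphs are 3-connected, and so is the result. Indeed, if two deleted vertices lie on the same side, then the other side is connected and acts as the vertex that it replaced. If they lie on different sides, then both sides stay connected and a joining edge survives.

\emph{Planarity.} Start from $\Phi_x$ and replace every variable with a cube gadget. Fold the torus onto a planar grid by placing the main tile $(i,j)$ at the point
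\[
\bigl(\min\{i,a-1-i\},\ \min\{j,b-1-j\}\bigr).
\]
Place the dummy tiles of its east and north links at the same point, and merge the twelve constraints at each point. The formula is still simple. Neighboring tiles lie at equal or adjacent points. So each cube gadget is attached either to a single merged constraint or to the two ends of a grid edge. In both cases, it can be drawn without crossings in a small region next to this vertex or along this edge.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\PP\ne\NP$, then by Ladner's theorem~\cite{Lad} some $L\in\NP\setminus\PP$ is not \NP-hard under Turing reductions. Theorem~\ref{thm:main} gives (i).

For a Turing machine $T$, let $L_T$ be the set of all words $x$ such that $T$ does not halt on the empty input within $|x|$ steps. The language $\Gamma_0$ for $L=L_T$ is computable from $T$. If $T$ halts, then some $\Phi_x$ is unsatisfiable. If not, then $A$ accepts every input, so no network has a bad component. Since $\Gamma_0$-formulas have no $\NAE_k$ constraints of their own, every core consists of link constraints. By Proposition~\ref{pro:sdr}, all $\Gamma_0$-formulas of degree at most $k$ are then satisfiable. Hence, $\kappa(\Gamma_0)\le k$ if and only if $T$ halts, which gives (ii).

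For (iii), take $L=\Sat\cup L_T$. If $T$ does not halt, then $\Sat_k(\Gamma_0)$ has only yes-instances. Otherwise, $L$ differs from \Sat{} in finitely many words, and $\Sat_k(\Gamma_0)$ is \NP-complete.
\end{proof}

\section{Conclusion}

For a hard language with threshold $\kappa\ge3$, the results can be summarized as follows.

\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
Occurrences & Complexity & Reference\\
\midrule
$k<\kappa$ & only yes-instances & definition of $\kappa$\\
$k=\kappa$ & can be equivalent to any $L\in\NP\setminus\PP$ & Theorem~\ref{thm:main}\\
$k>\kappa$ & \NP-complete & Theorem~\ref{thm:jump}\\
\bottomrule
\end{tabular}
\end{center}

Thus, classifications such as the one in~\cite{DDVW} cannot be extended to a dichotomy for all Boolean relations unless $\PP=\NP$, and the assumption of constants in~\cite{DF} cannot be dropped. On the other hand, for a fixed hard language and all sufficiently large $k$, or as soon as $k\ge3$ exceeds the arity of one relation that excludes a tuple, a single unsatisfiable instance already proves \NP-completeness.

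Our relations have very large arity, and our linear formulas need $k=3$ and contain cycles of length six. The following cases remain open.

\begin{qst}
Does a dichotomy hold for linear formulas if $k\ge4$, or for formulas of sufficiently large girth? Does it hold for all languages of symmetric relations?
\end{qst}

\section*{AI use disclosure}
This paper was written by an AI system. No computer search was used, and the proofs have not been machine-checked.

\end{document}
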